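\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\title{The Thermodynamic Limit of the Lyapunov Spectrum\\ for Products of Short-Range Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Ruelle asked in 1982 whether the Lyapunov exponents of a spatially extended system have a limiting distribution as the volume grows. We prove that they do for products of random matrices with finite-range entries on a torus of any dimension, for the Anderson model on strips and bars at every energy and disorder strength, and for noisy coupled map lattices under Dobrushin's condition. In each case the rescaled singular values of a product of $N$ factors on $n$ sites converge to the same limit when $N,n\to\infty$ at any relative rate. The disorder needs a density, but it need not be Gaussian, small or rotationally invariant. These results follow from a rate of convergence in the multiplicative ergodic theorem that is uniform in the dimension and optimal up to a logarithm. Its proof combines simultaneous concentration of all minors with a van der Waerden type inequality for principal minors. The same two tools show that the eigenvalues of the Hatano--Nelson model on a torus of any dimension converge to the Brown measure.
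\end{abstract}

\section{Introduction}
Let $(W_t)$ be a stationary ergodic sequence of random $n\times n$ matrices, and put
\[
X_{N,n}=W_N\cdots W_1 .
\]
Write $s_1\ge\dots\ge s_n$ for the singular values of $X_{N,n}$, $z_1,\dots,z_n$ for its eigenvalues, and $\gamma_i=\lim_N N^{-1}\log s_i$ for the Lyapunov exponents. We consider three probability measures on $[0,\infty)$:
\[
\rho_{N,n}=\frac1n\sum_{i=1}^n\delta_{s_i^{2/N}},\qquad
\sigma_{N,n}=\frac1n\sum_{i=1}^n\delta_{|z_i|^{2/N}},\qquad
\rho_{\infty,n}=\frac1n\sum_{i=1}^n\delta_{e^{2\gamma_i}} .
\]
For dense factors with i.i.d.\ entries, Hanin and Jiang \cite{HJ} proved that $\rho_{N,n}$ approaches the uniform law on $[0,1]$ however $N$ and $n$ tend to infinity. This is the mean-field case of an older question, raised by Ruelle \cite{Ruelle}: does $\rho_{\infty,n}$ converge when $n$ is the volume of a system with \emph{local} interactions? Our basic model of such a system is the following.

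\begin{condition}\label{c:model}
Fix $d\ge1$, a finite set $\mathcal S\subset\Z^d$, and laws $\mu_s$, $s\in\mathcal S$, on $\R$. Each $\mu_s$ has a bounded density and a finite moment of some positive order. Rows and columns are indexed by the torus $(\Z/L\Z)^d$, with $L$ larger than the diameter of $\mathcal S$, so that $n=L^d$. The entries $W_t(x,x+s)$, $s\in\mathcal S$, are independent with laws $\mu_s$, and all other entries vanish.
\end{condition}

Throughout, $\|X\|_{(k)}=s_1(X)\cdots s_k(X)$ and $\eps_N=N^{-1/2}\log(eN)$.

\begin{theorem}\label{t:main}
Under Condition~\ref{c:model} there is a probability measure $\rho$ on $[0,\infty)$ such that
\begin{enumerate}
\item[(i)] $\rho_{\infty,n}\to\rho$ weakly as $L\to\infty$;
\item[(ii)] $\rho_{N,n}\to\rho$ weakly in probability whenever $\min(N,L)\to\infty$;
\item[(iii)] $\sigma_{N,n}\to\rho$ weakly in probability whenever $\min(N,L)\to\infty$.
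\end{enumerate}
Moreover, there is $C$ depending only on $(\mu_s)$ such that for all $L,N$ and $k$,
\begin{equation}\label{e:rate}
\sum_{i\le k}\gamma_i\ \le\ \frac1N\,\E\log\|X_{N,n}\|_{(k)}\ \le\ \sum_{i\le k}\gamma_i+Cn\eps_N .
\end{equation}
If $\mathcal S=-\mathcal S$ and $\mu_s=\mu_{-s}$, all of this also holds, with the same $\rho$, when the torus is replaced by the box $\{1,\dots,L\}^d$.
\end{theorem}

Two features separate this statement from its mean-field counterpart.
\begin{itemize}
\item \textbf{There is no formula to aim for.} For dense factors, the volume of a $k$-frame grows in one step by an explicit amount that hardly depends on the frame. For local factors the growth depends strongly on the frame, and $\rho$ depends on the laws $\mu_s$. Existence has to be proved without computing the limit.
\item \textbf{The statement can fail.} With a drift and free boundary conditions, the limits $N\to\infty$ and $L\to\infty$ need not commute (Section~\ref{s:disc}). No argument based on local convergence alone can therefore succeed. Theorem~\ref{t:general} below identifies the obstruction as conjugation by a deterministic diagonal matrix.
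\end{itemize}

The method needs only one random variable per site. In particular it applies to the Anderson model on $\Z\times\Lambda$, where the cross-section $\Lambda$ has $n$ sites and Hamiltonian $H_\perp$. Its transfer matrices at energy $E\in\R$ are
\begin{equation}\label{e:transfer}
W_t=\begin{pmatrix}E-H_\perp-V_t&-\mathrm{Id}\\ \mathrm{Id}&0\end{pmatrix},\qquad V_t=\diag\big(V_t(x)\big)_{x\in\Lambda}.
\end{equation}
For these matrices the empirical measures are normalized by $2n$.

\begin{theorem}\label{t:anderson}
Let the $V_t(x)$ be i.i.d.\ and real, with a bounded density and a finite moment of some positive order. Then \eqref{e:rate} holds for every Hermitian $H_\perp$, with $C$ depending only on $|E|+\|H_\perp\|$ and the law of the potential. If $H_\perp$ is the adjacency matrix of the $d$-dimensional box or torus of side $L$, then (i) and (ii) hold, with the same limit for both.
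\end{theorem}

The method also applies to nonlinear dynamics. Let $\mathcal C$ be convolution on the torus with a fixed finitely supported kernel $(c_s)$. For real $c_s$, a nonconstant real-analytic $2\pi$-periodic function $f$, and $\varsigma>0$, consider the coupled map lattice
\begin{equation}\label{e:cml}
y_t=f(\phi_t),\qquad \phi_t=\mathcal Cy_{t-1}+\varsigma\xi_t .
\end{equation}
Here $f$ acts coordinatewise and the $\xi_t(x)$ are independent standard Gaussians. Let $\delta(a)$ be the largest total variation distance between $\mathcal N(0,\varsigma^2)$ and $\mathcal N(b,\varsigma^2)$, reduced modulo $2\pi$, over $|b|\le a$. Dobrushin's condition is
\begin{equation}\label{e:dob}
\kappa:=\sum_s\delta\big(|c_s|(\max f-\min f)\big)<1 .
\end{equation}
It holds for every $\varsigma>0$ if the couplings $c_s$, $s\neq0$, are small enough, and for every kernel if $\varsigma$ is large enough.

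\begin{theorem}\label{t:cml}
Under \eqref{e:dob}, conclusions (i)--(iii) and \eqref{e:rate} hold for the Jacobians $W_t=\diag(f'(\phi_t))\,\mathcal C$ along the stationary trajectory of \eqref{e:cml}.
\end{theorem}

Our last result concerns a single non-Hermitian operator. Allow complex $c_s$, and let $H_L=\mathcal C+V$ on the torus, with $V$ a bounded i.i.d.\ potential. The empirical singular value distribution of $H_L-z$ converges to a law $\nu_z$, by the method of moments. The \emph{Brown measure} of the model is $(2\pi)^{-1}\Delta_z\int\log s\,d\nu_z(s)$.

\begin{theorem}\label{t:brown}
Suppose that the law of $V(x)$ is compactly supported and has a bounded density on $\R$ or on $\C$. Then, for every $d$ and every kernel $(c_s)$, the empirical eigenvalue distribution of $H_L$ converges weakly in probability to the Brown measure.
\end{theorem}

\subsubsection*{Outline of the article.}
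Section~\ref{s:related} describes earlier work. Section~\ref{s:ideas} states the general estimate behind Theorems~\ref{t:main} and~\ref{t:cml} and derives it from three propositions. Section~\ref{s:disc} discusses sharpness and open problems. Section~\ref{s:aux} contains the auxiliary lemmas, and Section~\ref{s:proofs} completes all proofs.

\section{Related works}\label{s:related}
After Ruelle's paper, a limiting Lyapunov spectrum was observed numerically in oscillator chains \cite{LPR} and in Anderson strips \cite{PA}. Random matrix models of such chains were studied by Eckmann and Wayne \cite{EW}. Sinai \cite{Sinai} proposed taking the infinite-volume limit \emph{before} the long-time limit. In that order, convergence follows from subadditivity, and it now belongs to a general multiplicative ergodic theorem for von Neumann algebras \cite{BHL}. Subadditivity bounds the finite-volume exponents from one side only. To our knowledge the matching bound, and with it the existence of the limit in Ruelle's order, was open for the models above. For Anderson strips the \emph{sum} of the positive exponents is accessible through the Thouless formula \cite{CS}, but that sum does not determine their distribution.

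Much more is known for mean-field factors. The triangle law is due to Newman \cite{Newman} and Isopi and Newman \cite{IN}. Hanin and Paouris \cite{HP} proved it at arbitrary relative rates for Gaussian entries, and Hanin and Jiang \cite{HJ} did so for general entries. Our use of partial products of singular values and of small-ball estimates for determinants follows these two papers. More recently, Drogin \cite{Drogin} proved lower bounds of optimal order on the Lyapunov gaps of the block Anderson model with GOE blocks. Lyapunov spectra have also been computed, by methods of theoretical physics, for a multichannel Schr\"odinger equation \cite{Grabsch} and for random neural networks \cite{Clark}. In these models the disorder couples all channels to one another.

The model in Theorem~\ref{t:brown} includes that of Hatano and Nelson \cite{HN}. Its one-dimensional nearest-neighbour case was solved by Goldsheid and Khoruzhenko \cite{GK} using transfer matrices. In general, convergence to the Brown measure holds after adding a suitable small dense Gaussian matrix \cite{Sniady}. Theorem~\ref{t:brown} needs no added noise.

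Three borrowed ideas enter the proof. Proposition~\ref{p:principal} is an application of Gurvits' capacity method \cite{Gurvits}, in the form with fractional exponents developed by Anari and Oveis Gharan \cite{AOG} and Straszak and Vishnoi \cite{SV}. Lemma~\ref{l:conc} is a blowing-up argument in the style of Marton \cite{Marton}. The use of concentration and reflection to reverse a subadditive inequality comes from first-passage percolation \cite{Alexander}.

\section{Main ideas and proof outline}\label{s:ideas}
We abbreviate $X_{N,n}$ to $X_N$. For $I,J\subset[n]$ of equal size, $X[I,J]$ is the minor with rows $I$ and columns $J$, and $X[\emptyset,\emptyset]=1$. Put
\[
U(X)=\sum_i\log_+s_i(X)=\max_{0\le k\le n}\log\|X\|_{(k)},\qquad U^\circ(X)=\sum_i\log_+|z_i(X)| .
\]
Then $U(XY)\le U(X)+U(Y)$, and $U^\circ\le U$ by Weyl's inequality. Since $\|X\|_{(k)}$ is the operator norm of the matrix of $k\times k$ minors,
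\begin{equation}\label{e:minors}
0\le\log\|X\|_{(k)}-\max_{|I|=|J|=k}\log|X[I,J]|\le\log\binom nk\le n\log2
\end{equation}
whenever $\|X\|_{(k)}>0$.

We work in the following generality. Row $x$ of $W_t$ equals $\omega_{t,x}^{T}B_x$, where $\omega_{t,x}\in\R^m$ is random and $B_x\in\C^{m\times n}$ is deterministic and arbitrary. The variables are stationary and ergodic in $t$. They satisfy two conditions, with constants $\theta\in(0,1]$ and $K$.

\begin{condition}\label{c:spread}
For every $(t,x)$ and all $a\in\R$, $b\in\R^m$ with $a^2+|b|^2=1$,
\[
\E\Big[\,|a+\langle b,\omega_{t,x}\rangle|^{\pm\theta}\ \Big|\ \text{all other variables}\Big]\le K .
\]
\end{condition}

\begin{condition}\label{c:conc}
Let $g$ be a function of the $M=nN$ variables with $1\le t\le N$ that changes by at most $1$ when one variable is changed. Then $\P(g-\E g\ge r)\le e^{-r^2/(KM)}$ for all $r>0$.
\end{condition}

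Condition~\ref{c:conc} holds for independent variables, by the bounded differences inequality. We call the model \emph{symmetric} if at least one of the following holds:
\begin{itemize}
\item the law of $X_N$ is invariant under conjugation by a transitive group of permutations;
\item $X_N$ and its transpose have the same law.
\end{itemize}

\begin{theorem}\label{t:general}
Assume Conditions~\ref{c:spread} and~\ref{c:conc}, and let $\Gamma=\sum_i\max(\gamma_i,0)$. There is $C=C(\theta,K)$ such that the following hold for all $n$ and $N$.
\begin{enumerate}
\item[(a)] The three numbers
\[
\Gamma,\qquad \frac1N\E\,U^\circ(X_N),\qquad \frac1N\inf_{u\in\R^n}\E\,U\big(e^{\diag u}X_Ne^{-\diag u}\big)
\]
differ from one another by at most $Cn\eps_N$.
\item[(b)] If the model is symmetric, then $\E|N^{-1}U(X_N)-\Gamma|+\E|N^{-1}U^\circ(X_N)-\Gamma|\le Cn\eps_N$.
\end{enumerate}
\end{theorem}

The constant does not depend on the $B_x$. The theorem therefore applies to $e^{-\tau}W_t$ for every $\tau\in\R$, and so it controls the whole spectrum. Upper bounds on $\Gamma$ come from subadditivity. The three steps below give the lower bound.

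\paragraph{Step 1: Replacing every minor by its mean.}
Call a polynomial \emph{multi-affine} if it is affine in each $\omega_{t,x}$ separately. By the Cauchy--Binet formula, every minor of $X_N$ is multi-affine. Let $\mathcal P$ be the set of pairs $(I,J)$ whose minor is not the zero polynomial, and put
\[
F(I,J)=\E\log|X_N[I,J]|,\qquad (I,J)\in\mathcal P .
\]

\begin{proposition}\label{p:conc}
Each $F(I,J)$ is finite, and $Z=\max_{\mathcal P}\big|\log|X_N[I,J]|-F(I,J)\big|$ satisfies $\E Z\le CnN\eps_N$.
\end{proposition}

The reason is that there are at most $4^n$ minors, while each depends on $nN$ variables.

\paragraph{Step 2: From arbitrary minors to principal minors.}
A large minor $X_N[I,J]$ cannot be iterated in time unless $I=J$. For local factors, moving $I$ to $J$ may take a time comparable to the diameter of the system. We avoid this transport problem by an algebraic inequality.

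Call a law $\pi$ on pairs $(I,J)$ with $|I|=|J|$ \emph{balanced} if $\pi(x\in I)=\pi(x\in J)$ for every $x$, and write $\alpha_x$ for the common value. Let $h(\alpha)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)$.

\begin{proposition}\label{p:principal}
For every $X\in\C^{n\times n}$ and every balanced $\pi$,
\[
\log\sum_{Q\subset[n]}|X[Q,Q]|^2\ \ge\ 2\,\E_\pi\log|X[I,J]|-\sum_xh(\alpha_x).
\]
\end{proposition}

\paragraph{Step 3: Gluing principal minors.}
Cancellation could still spoil the growth when blocks of $N$ factors are multiplied together. The randomness of one factor per block prevents this, at a cost that does not grow with $N$.

\begin{proposition}\label{p:glue}
If $(Q,Q)\in\mathcal P$ and $\ell\ge1$, then $\E\,U^\circ(X_{\ell N})\ge\ell\big(F(Q,Q)-Cn\big)$.
\end{proposition}

\paragraph{Combining the three steps.}
Let $\Phi$ be the infimum in Theorem~\ref{t:general}(a), without the factor $1/N$, and put $\Delta=nN\eps_N\ge n$. A fixed conjugation changes neither the eigenvalues nor the Lyapunov exponents. Subadditivity and Weyl's inequality therefore give
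\begin{equation}\label{e:upper}
N\Gamma\le\Phi,\qquad \E\,U^\circ(X_N)\le\Phi .
\end{equation}
Conjugation by $e^{\diag u}$ multiplies $X_N[I,J]$ by $e^{u(I)-u(J)}$, where $u(I)=\sum_{x\in I}u_x$. By \eqref{e:minors} and Proposition~\ref{p:conc},
\[
\Phi\le\inf_u\max_{\mathcal P}\big(F(I,J)+u(I)-u(J)\big)+C\Delta=F_*+C\Delta,
\qquad F_*:=\max_{\pi\text{ balanced on }\mathcal P}\E_\pi F .
\]
The equality is linear programming duality. Balanced laws exist because $(\emptyset,\emptyset)\in\mathcal P$.

Apply Proposition~\ref{p:principal} to $X_N$ with an optimal $\pi$. It gives
\[
\max_Q\log|X_N[Q,Q]|\ge\E_\pi\log|X_N[I,J]|-n\log2 .
\]
Taking expectations and using Proposition~\ref{p:conc} again, we find a deterministic $Q$ with $F(Q,Q)\ge F_*-C\Delta$. Proposition~\ref{p:glue} with $\ell=1$ now gives $\E\,U^\circ(X_N)\ge F_*-C\Delta$. Letting $\ell\to\infty$ instead, and using $U^\circ\le U$, gives $N\Gamma\ge F_*-C\Delta$. Together with \eqref{e:upper}, this proves (a).

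For (b), let $(I,J)$ maximize $F$. In the transitive case, let $\pi$ be uniform on the orbit of $(I,J)$. In the other case, let $\pi$ be uniform on $\{(I,J),(J,I)\}$. Both laws are balanced, so $F_*=\max F$. By \eqref{e:minors}, $|U(X_N)-\max F|\le Z+n\log2$, which proves the claim for $U$. The claim for $U^\circ$ follows because $U-U^\circ$ is nonnegative and has mean at most $C\Delta$. This proves Theorem~\ref{t:general}, given the three propositions. \qed

\section{Discussions}\label{s:disc}
\paragraph{Dependence on the boundary conditions.}
Take $d=1$ and $\mathcal S=\{0,1\}$, and suppose that $a_s=\int\log|w|\,d\mu_s(w)$ satisfies $a_1>a_0$. On an interval the factors are triangular, so every Lyapunov exponent equals $a_0$. On the circle,
\[
\det W_t=\prod_xW_t(x,x)\pm\prod_xW_t(x,x+1),
\]
so the average exponent tends to $a_1$, and $\rho\ne\delta_{e^{2a_0}}$. At fixed $N$ the interval and the circle have the same large-$L$ limit. Thus the two limits do not commute on the interval. This is the non-Hermitian skin effect, and the infimum over $u$ in Theorem~\ref{t:general} accounts for it.

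\paragraph{Dependence on $N$.}
For $\mathcal S=\{0\}$ the numbers $\log s_i(X_N)$ are the order statistics of $n$ independent random walks. With $k=\lfloor n/2\rfloor$, the error in \eqref{e:rate} is then of order $n/\sqrt N$. Only the logarithm in $\eps_N$ can be improved.

\paragraph{The limit measure.}
Suppose the $\mu_s$ have bounded support, and let $(\mathcal A\psi)_t=W_t\psi_{t-1}$ on $\ell^2(\Z^{d+1})$. Then $(\mathcal A^*)^N\mathcal A^N$ is a direct sum of infinite-volume copies of $X_N^*X_N$. By a theorem of Haagerup and Schultz \cite{HS}, $\rho$ is the law of $|z|^2$ under the Brown measure of $\mathcal A$. We do not use this fact.

\paragraph{Dense factors.}
The rows considered in \cite{HJ} satisfy Condition~\ref{c:spread} uniformly in $n$. This follows from Lemma~\ref{l:check} and the bound on one-dimensional marginals in \cite{RV}. Theorem~\ref{t:general}(b) therefore covers that model too, although it does not give the tail bounds proved there.

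\paragraph{What remains open.}
We do not treat Ruelle's question for noiseless dynamics, for coupled maps outside \eqref{e:dob}, or for Bernoulli potentials. Some regularity is needed in Theorem~\ref{t:main}: if every $\mu_s$ has an atom at $0$, then all $\gamma_i=-\infty$. Our results concern the global distribution. They do not control individual exponents, such as the smallest positive exponent of an Anderson strip.

\section{Review of auxiliary technical results}\label{s:aux}
\paragraph{Notation.}
In this section $\omega_1,\dots,\omega_M\in\R^m$ is any family satisfying Conditions~\ref{c:spread} and~\ref{c:conc}, and constants depend only on $\theta$ and $K$. Polynomials take values in a finite-dimensional Euclidean space, for example $\C$.

Given a multi-affine $P$ and $S\subset[M]$, regard $P$ as a polynomial in the coordinates of $(\omega_j)_{j\in S}$. Let $\|P\|_S$ be the $\ell^2$ norm of its coefficients. This is a function of the variables outside $S$, and $\|P\|_\emptyset=|P|$.

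\paragraph{A polynomial is comparable to its coefficients.}
\begin{lemma}\label{l:coef}
Let $P$ be a nonzero multi-affine polynomial. Then $P\neq0$ almost surely, and for every $S$,
\[
\E\big(|P|/\|P\|_S\big)^{\pm\theta}\le K_1^{|S|},\qquad \E\,\big|\log|P|-\log\|P\|_S\big|\le C|S| ,
\]
where $K_1=K_1(\theta,K)\ge1$.
\end{lemma}
\begin{proof}
First let $p$ be a vector-valued affine function of one variable $\omega_j$, with coefficient norm $1$. Condition on all other variables. Write $|p|^2=\sum_i\lambda_ip_i^2$, where $\lambda_i\ge0$, $\sum_i\lambda_i=1$, and each $p_i$ is real affine with coefficient norm $1$. Convexity of $y\mapsto y^{-\theta/2}$ gives $\E|p|^{-\theta}\le K$.

For the positive moment, let $g$ be an independent standard Gaussian vector, so that $|p|^\theta=c_\theta\E_g|\langle g,p\rangle|^\theta$. The coefficient norm of $\langle g,p\rangle$ has second moment $1$. Hence $\E|p|^\theta\le c_\theta K$.

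Now write $S=\{j_1,\dots,j_r\}$ and $S_i=\{j_1,\dots,j_i\}$. The ratio $|P|/\|P\|_S$ is the product of the factors $\|P\|_{S_{i-1}}/\|P\|_{S_i}$. The $i$th factor has the form $|p(\omega_{j_i})|$ just considered, and the later factors do not depend on $\omega_{j_i}$. Integrating out $\omega_{j_1},\omega_{j_2},\dots$ in turn gives the first bound. The same argument, run downward from the nonzero constant $\|P\|_{[M]}$, shows that all these norms are almost surely positive. The second bound follows from Jensen's inequality and $e^{\theta|y|}\le e^{\theta y}+e^{-\theta y}$.
\end{proof}

\paragraph{Simultaneous concentration.}
Put $\psi(s)=s+\sqrt{sM}\log(e+M/s)$.
\begin{lemma}\label{l:conc}
Let $s\ge1$. For any family $(P_i)$ of at most $e^s$ nonzero multi-affine polynomials,
\[
\E\max_i\big|\log|P_i|-\E\log|P_i|\big|\le C\psi(s).
\]
\end{lemma}
\begin{proof}
Fix one polynomial $P$, and let $\mathfrak m$ be a median of $\log|P|$. We show that for every $s\ge1$,
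\begin{equation}\label{e:tail}
\P\big(\big|\log|P|-\mathfrak m\big|>C\psi(s)\big)\le 3e^{-s}.
\end{equation}
This suffices. Indeed, $\psi(s)/s$ is decreasing, so $\psi(s+v)\le(1+v)\psi(s)$ for $v\ge0$. A union bound and integration over $v$ give the lemma with medians in place of means. The same bound controls the distance between each mean and its median.

Set
\[
r=\min\big(M,\lceil C_1\sqrt{sM}\,\rceil\big),\qquad T=C_2\big(s+r\log(eM/r)\big),
\]
with constants $C_1,C_2\ge1$ chosen below. Note that $T\le C\psi(s)$. Call $\omega$ \emph{regular} if $\big|\log|P|-\log\|P\|_S\big|\le T$ at $\omega$ for every $S$ of size $r$. By Lemma~\ref{l:coef},
\[
\P(\omega\text{ is not regular})\le2(eM/r)^rK_1^re^{-\theta T}\le e^{-s}/4
\]
when $C_2$ is large.

There is therefore a compact set $A$, of probability at least $1/5$, consisting of regular points at which $\log|P|\le\mathfrak m$. Let $D$ be the Hamming distance to $A$. Condition~\ref{c:conc} applied to $-D$ gives $\E D\le C\sqrt M$. Applied to $D$, it gives $\P(D>r)\le e^{-s}$ when $C_1$ is large.

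Suppose $\omega$ is regular and $D(\omega)\le r$. Then $\omega$ agrees with some $\omega'\in A$ outside a set $S$ of size $r$. The value of $\|P\|_S$ is the same at both points, so $\log|P(\omega)|\le\mathfrak m+2T$. The lower tail is treated in the same way, and \eqref{e:tail} follows.
\end{proof}

\paragraph{Checking the small-ball condition.}
\begin{lemma}\label{l:check}
Suppose the $\omega_j$ are independent. Suppose also that for every unit vector $b$, the variable $\langle b,\omega_j\rangle$ has density at most $K_0$ and $p$th absolute moment at most $K_0$, for some $p>0$. Then Condition~\ref{c:spread} holds with constants depending only on $p$ and $K_0$.
\end{lemma}
\begin{proof}
The positive moment is immediate. Let $a^2+|b|^2=1$ and $t\le1/16$, and consider the event $|a+\langle b,\omega_j\rangle|\le t$. If $|b|\ge\sqrt t$, its probability is at most $2K_0\sqrt t$. Otherwise $|a|\ge1/2$, so the event forces $|\langle b,\omega_j\rangle|\ge|b|/(4\sqrt t)$, and its probability is at most $K_0(4\sqrt t)^p$. Any $\theta<\min(1,p)/2$ will do.
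\end{proof}

This lemma covers the independent variables in Theorems~\ref{t:main}, \ref{t:anderson} and~\ref{t:brown}.

\paragraph{Stable polynomials.}
A polynomial is \emph{stable} if it has no zero at which all variables lie in the open upper half-plane. The class of polynomials that are stable or identically zero is closed under identifying two variables, under differentiation (Gauss--Lucas), and under setting a variable equal to a real number (Hurwitz); see \cite{Wagner}.

If $a+bp+cq+dpq$ has real coefficients and belongs to this class, then
\begin{equation}\label{e:rayleigh}
ad\le bc .
\end{equation}
Otherwise, for $\operatorname{Im}q>0$, the root $p=-(a+cq)/(b+dq)$ would have imaginary part $(ad-bc)\operatorname{Im}q/|b+dq|^2>0$.

\section{Remainder of the proofs}\label{s:proofs}
\subsection{Remaining proofs in Steps 1 and 2}
\begin{proof}[Proof of Proposition~\ref{p:conc}]
Finiteness follows from Lemma~\ref{l:coef} with $S$ the set of all variables. The bound is Lemma~\ref{l:conc} with $M=nN$ and $s=2n$.
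\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:principal}]
We may assume that the right side is finite. By the Cauchy--Binet formula,
\[
g_0(p,q):=\det\big(\diag q+X^*(\diag p)X\big)=\sum_{|I|=|J|}|X[I,J]|^2\prod_{x\in I}p_x\prod_{x\notin J}q_x .
\]
This polynomial is stable, because the matrix has positive definite imaginary part when all variables lie in the upper half-plane.

For a polynomial $g$ in the variables $(p_x,q_x)_{x>j}$, define
\[
\operatorname{Cap}(g)=\inf_{p,q>0}\ g(p,q)\prod_{x>j}p_x^{-\alpha_x}q_x^{-(1-\alpha_x)} .
\]
For positive $p,q$, the value $g_0(p,q)$ is at least each of its terms. Take logarithms and average over $\pi$. Since $\pi$ is balanced, this gives
\begin{equation}\label{e:cap}
\log\operatorname{Cap}(g_0)\ge2\,\E_\pi\log|X[I,J]| .
\end{equation}

Define $g_1,\dots,g_n$ recursively. Write $g_{j-1}=a+bp_j+cq_j+dp_jq_j$, where $a,b,c,d$ are polynomials in the later variables, and put $g_j=b+c$. This keeps exactly the terms in which $j$ belongs to both or to neither of $I$ and $J$. Hence $g_n=\sum_Q|X[Q,Q]|^2$. Also, $g_j$ is obtained from $g_{j-1}$ by setting $p_j=q_j=w$ and differentiating at $w=0$. So every $g_j$ is stable or zero.

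Fix positive values of the later variables, and write $\alpha=\alpha_j$. Then $a,b,c,d\ge0$, and $ad\le bc$ by \eqref{e:rayleigh}. We claim that
\begin{equation}\label{e:onestep}
\inf_{p,q>0}\frac{a+bp+cq+dpq}{p^\alpha q^{1-\alpha}}\le e^{h(\alpha)}(b+c).
\end{equation}
By increasing $b$ and $c$ slightly, and then $a$ if necessary, we may assume that $a,b,c>0$ and still $ad\le bc$. The numerator is then at most $(a+bp)(a+cq)/a$. We have
\[
\inf_p\,(a+bp)p^{-\alpha}=e^{h(\alpha)}a^{1-\alpha}b^\alpha,\qquad
\inf_q\,(a+cq)q^{\alpha-1}=e^{h(\alpha)}a^{\alpha}c^{1-\alpha}.
\]
So the left side of \eqref{e:onestep} is at most $e^{2h(\alpha)}b^\alpha c^{1-\alpha}$. The weighted arithmetic--geometric mean inequality gives $e^{h(\alpha)}b^\alpha c^{1-\alpha}\le b+c$, which proves the claim.

It follows that $\operatorname{Cap}(g_j)\ge e^{-h(\alpha_j)}\operatorname{Cap}(g_{j-1})$. Since $\operatorname{Cap}(g_n)=g_n$, the proposition follows from \eqref{e:cap}.
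\end{proof}

\subsection{Remaining proofs in Step 3}
\begin{proof}[Proof of Proposition~\ref{p:glue}]
Let $k=|Q|$, and put $X^{(j)}=W_{jN}\cdots W_{(j-1)N+1}$. The $k$th elementary symmetric function of the eigenvalues of $X_{\ell N}$ is
\[
P=\sum_{|Q_1|=\dots=|Q_\ell|=k}\ \prod_{j=1}^\ell X^{(j)}[Q_j,Q_{j-1}],\qquad Q_0=Q_\ell .
\]
In particular, $\log|P|\le U^\circ(X_{\ell N})+n\log2$.

Let $S=\{(jN,x):j\le\ell,\ x\in[n]\}$. The term indexed by $(Q_1,\dots,Q_\ell)$ is homogeneous linear in $\omega_{jN,x}$ when $x\in Q_j$, and does not involve $\omega_{jN,x}$ otherwise. Different terms therefore have no monomial in the $S$-variables in common. Hence $\|P\|_S\ge\|P_0\|_S$, where $P_0=\prod_jX^{(j)}[Q,Q]$.

Two applications of Lemma~\ref{l:coef}, followed by stationarity, give
\[
\E\log|P|\ge\E\log|P_0|-C\ell n=\ell F(Q,Q)-C\ell n.\qedhere
\]
\end{proof}

\subsection{Completion of the proofs of Theorems~\ref{t:main} and~\ref{t:cml}}\label{s:completion}
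\paragraph{The hypotheses of Theorem~\ref{t:general}.}
Under Condition~\ref{c:model}, take $\omega_{t,x}=(W_t(x,x+s))_{s\in\mathcal S}$ and use Lemma~\ref{l:check}. On the box, $B_x$ discards the coordinates that point outside. The model is symmetric, by translations on the torus and by transposition on the box.

For \eqref{e:cml}, take $\omega_{t,x}=f'(\phi_t(x))$ and regard $\phi_t$ modulo $2\pi$. Given the rest of the trajectory, the density of $\phi_t(x)$ is proportional to a product of boundedly many wrapped Gaussian densities. It is therefore bounded uniformly in $L$. The analytic functions $a+bf'$ with $a^2+b^2=1$ form a compact family that does not contain zero. Their orders of vanishing are thus bounded by some $p\ge1$, and the standard sublevel set estimate gives
\[
\big|\{\phi\in[0,2\pi]:|a+bf'(\phi)|\le t\}\big|\le Ct^{1/p}.
\]
This proves Condition~\ref{c:spread}.

Next, couple two copies of the chain $(\phi_t)$ optimally at each site. By \eqref{e:dob}, the expected number of disagreements contracts by the factor $\kappa$ at each step. So there is a unique stationary law, which is ergodic and translation invariant. Reveal the variables $\phi_t(x)$, $t\le N$, one at a time, in order of increasing $t$. For $g$ as in Condition~\ref{c:conc}, the coupling bounds the martingale increment at $(t,x)$ by $\kappa^{\max(1-t,0)}/(1-\kappa)$. The squares of these bounds sum to at most $CnN$, and Azuma's inequality gives Condition~\ref{c:conc}.

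Finally, run the coupling for two large tori inside a backward light cone of depth $T$. It leaves a disagreement at the tip with probability at most $\kappa^T$. Hence the stationary laws converge locally as $L\to\infty$.

\paragraph{The estimate uniform in the volume.}
For a probability measure $\nu$ on $[0,\infty)$, put
\[
\mathcal U_\tau(\nu)=\int\big(\tfrac12\log r-\tau\big)_+\,d\nu(r).
\]
Theorem~\ref{t:general}(b), applied to $e^{-\tau}W_t$, says that uniformly in $\tau$ and $L$,
\begin{equation}\label{e:uniform}
\E\big|\mathcal U_\tau(\rho_{N,n})-\mathcal U_\tau(\rho_{\infty,n})\big|\le C\eps_N .
\end{equation}
The same holds with $\sigma_{N,n}$ in place of $\rho_{N,n}$.

For every $\tau$ we have
\[
\frac1N\log\|X_N\|_{(k)}\le k\tau+n\,\mathcal U_\tau(\rho_{N,n}),
\qquad\text{while}\qquad
\sum_{i\le k}\gamma_i=\inf_\tau\big(k\tau+n\,\mathcal U_\tau(\rho_{\infty,n})\big).
\]
So \eqref{e:uniform} gives the upper bound in \eqref{e:rate}. The lower bound is subadditivity.

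\paragraph{The limit at fixed $N$.}
Horn's inequalities and the arithmetic--geometric mean inequality give
\[
\sum_is_i(X_N)^{\theta/N}\le\frac1N\sum_{t\le N}\sum_is_i(W_t)^\theta\le\frac1N\sum_{t\le N}\sum_x|\text{row $x$ of }W_t|^\theta .
\]
The last step uses the concavity of $y\mapsto y^{\theta/2}$. Thus
\begin{equation}\label{e:moment}
\E\int r^{\theta/2}\,d\rho_{N,n}(r)\le C .
\end{equation}
By Fatou's lemma the same bound holds for $\rho_{\infty,n}$.

Fix $N$. Suppose first that the entries are bounded. Then $n^{-1}\E\tr(X_N^*X_N)^j$ is an average over sites of expectations of local polynomials. It converges as $L\to\infty$, to the same limit for boxes and tori. Hence $\E\rho_{N,n}$ converges weakly.

In general, clip the variables at a level $T$. This alters an expected fraction $\eta(T)$ of the rows of each factor, where $\eta(T)\to0$ as $T\to\infty$. By the rank inequality for singular values, it moves $\E\rho_{N,n}$ by at most $N\eta(T)$ in Kolmogorov distance. So $\E\rho_{N,n}$ converges in this case too. By \eqref{e:moment}, the limit $\lim_L\E\,\mathcal U_\tau(\rho_{N,n})$ exists for all $N$ and $\tau$.

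\paragraph{Exchanging the limits.}
By \eqref{e:uniform}, the upper and lower limits of $\mathcal U_\tau(\rho_{\infty,n})$ as $L\to\infty$ differ by at most $2C\eps_N$. Since $N$ is arbitrary, they coincide, and their value is the same for boxes and tori.

The function $\tau\mapsto\mathcal U_\tau(\nu)$ is convex, with right derivative $-\nu((e^{2\tau},\infty))$. It therefore determines $\nu$. Together with the tightness and uniform integrability given by \eqref{e:moment}, this proves (i).

If $\min(N,L)\to\infty$, then \eqref{e:uniform} shows that $\mathcal U_\tau(\rho_{N,n})\to\mathcal U_\tau(\rho)$ in $L^1$ for every $\tau$. By convexity the derivatives converge in probability wherever the limit is differentiable. This is (ii), and the proof of (iii) is identical. \qed

\subsection{Proof of Theorem~\ref{t:anderson}}
The rows of \eqref{e:transfer} are not homogeneous in the random variables, so Step 3 must be modified. All minors are still multi-affine in the $V_t(x)$, and Lemmas~\ref{l:coef} and~\ref{l:conc} apply.

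Put $A=E-H_\perp$ and $\Omega=\left(\begin{smallmatrix}0&-\mathrm{Id}\\ \mathrm{Id}&0\end{smallmatrix}\right)$. Then $X_N^*\Omega X_N=\Omega$, so $\|X_N\|_{(k)}=\|X_N\|_{(2n-k)}$. It is therefore enough to prove \eqref{e:rate} for $k\le n$. Let $\lambda_k=\E\log\|X_N\|_{(k)}$, and let $G_N$ be the upper left $n\times n$ block of $X_N$.

\paragraph{The corner block carries the growth.}
We claim that
\begin{equation}\label{e:corner}
\E\log\|G_{N+2}\|_{(k)}\ge\lambda_k-Cn .
\end{equation}
We have
\[
G_{N+2}=\begin{pmatrix}-V_{N+2}&-\mathrm{Id}\end{pmatrix}Y\begin{pmatrix}-V_1\\ \mathrm{Id}\end{pmatrix},\qquad
Y=\begin{pmatrix}\mathrm{Id}&0\\-A&\mathrm{Id}\end{pmatrix}W_{N+1}\cdots W_2\begin{pmatrix}\mathrm{Id}&A\\0&\mathrm{Id}\end{pmatrix}.
\]
Here $Y^*\Omega Y=Y\Omega Y^*=\Omega$ and $\E\log\|Y\|_{(k)}\ge\lambda_k-Cn$.

Let $R=2^{-1/2}\left(\begin{smallmatrix}\mathrm i\,\mathrm{Id}\\ \mathrm{Id}\end{smallmatrix}\right)$ and $\Pi=RR^*$, so that $\Omega=\mathrm i(2\Pi-1)$. The two identities for $Y$ give
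\[
2Y^*\Pi Y\ge Y^*Y-1,\qquad 2(R^*YR)(R^*YR)^*=R^*YY^*R+1 .
\]
For $j\le n$, it follows that
\[
s_j(R^*YR)^2=\tfrac12\big(s_j(R^*Y)^2+1\big)\ge\tfrac14s_j(Y)^2 .
\]
At the complex point $V_1=V_{N+2}=-\mathrm i\,\mathrm{Id}$ we have $G_{N+2}=-2R^*YR$. At that point, then, $\|G_{N+2}\|_{(k)}\ge\|Y\|_{(k)}$.

Let $P$ be the vector of all $k\times k$ minors of $G_{N+2}$, and let $S$ index the $2n$ variables in $V_1$ and $V_{N+2}$. By Cauchy--Schwarz, the value of $|P|$ at that point is at most $2^n\|P\|_S$. So $\|P\|_S\ge2^{-n}\|Y\|_{(k)}$. Since $|P|\le2^n\|G_{N+2}\|_{(k)}$ everywhere, Lemma~\ref{l:coef} gives \eqref{e:corner}.

\paragraph{Gluing by reflection.}
By \eqref{e:corner}, \eqref{e:minors} and Lemma~\ref{l:conc}, there are deterministic $I,J$ of size $k$ with
\[
F:=\E\log|G_{N+2}[I,J]|\ge\lambda_k-CnN\eps_N .
\]
Conjugation by $\diag(\mathrm{Id},-\mathrm{Id})$ takes each $W_t$ to $W_t^*$. Hence $G_{N+2}^*$ has the same law as $G_{N+2}$, and $\E\log|G_{N+2}[J,I]|=F$ as well.

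Now take $2\ell$ stretches of $N+2$ layers, separated by single junction layers, and let $G$ be the corner block of the whole product. As a function of the potential $V$ in one junction layer,
\[
G=-G'VG''+(\text{terms free of }V),
\]
where $G'$ and $G''$ are the corner blocks of the products on the two sides. For $|Q|=k$, the coefficient of $\prod_{x\in Q}V(x)$ in $G[I,I]$ is therefore $\pm G'[I,Q]\,G''[Q,I]$.

Apply this at every junction, choosing the sets $J,I,J,\dots,J$ in turn. One coefficient of $G[I,I]$ in the junction variables is then, up to sign, a product of $2\ell$ minors, each with expected logarithm $F$. Lemma~\ref{l:coef} gives $\E\log|G[I,I]|\ge2\ell(F-Cn)$. Letting $\ell\to\infty$,
\[
(N+3)\sum_{i\le k}\gamma_i\ge\lambda_k-CnN\eps_N .
\]
Since $\sum_{i\le k}\gamma_i\le\E\log\|W_1\|_{(k)}\le Cn$, this proves \eqref{e:rate}.

\paragraph{Conclusion.}
Lemma~\ref{l:conc} and \eqref{e:minors} give
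\[
\E\max_k\big|\log\|X_N\|_{(k)}-\lambda_k\big|\le CnN\eps_N .
\]
Since $U(e^{-\tau N}X_N)=\max_k(\log\|X_N\|_{(k)}-\tau Nk)$, this estimate and \eqref{e:rate} imply \eqref{e:uniform}. The last two paragraphs of Section~\ref{s:completion} now apply without change and prove (i) and (ii). \qed

\subsection{Proof of Theorem~\ref{t:brown}}
Fix $z$, and put $D=H_L-z$ and $a=\int\log s\,d\nu_z(s)$. Choose $r_0\ge1$ with $\|D\|\le r_0$ for all $L$. We show that
\begin{equation}\label{e:logdet}
n^{-1}\log|\det D|\to a\quad\text{in probability}.
\end{equation}
The spectra lie in a fixed disc, so these logarithmic potentials are bounded in $L^2_{\rm loc}$ as functions of $z$. Thus \eqref{e:logdet} for all $z$ implies convergence in $L^1_{\rm loc}$, in probability. Taking Laplacians then proves the theorem.

By Lemma~\ref{l:conc} with $s=1$, it is enough to prove that $n^{-1}\E\log|\det D|\to a$. Weak convergence of the singular values gives $\limsup n^{-1}\E\log|\det D|\le a$. Lemma~\ref{l:coef} gives $\E\log|\det D|\ge-Cn$, because the coefficient of $\prod_xV(x)$ is $1$. So $a>-\infty$, and $\nu_z$ has no atom at $0$.

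Fix a small $\delta>0$ and let $k=n-\lfloor\delta n\rfloor$. Below, $o_\delta(1)$ denotes a quantity that tends to zero when first $L\to\infty$ and then $\delta\to0$. With probability tending to one, $s_k(D)$ is bounded below by a positive constant depending on $\delta$. Hence, with probability tending to one,
\[
n^{-1}\log\|D\|_{(k)}\ge a-\delta\log r_0-o(1).
\]
There are at most $e^{2nh(\delta)}$ minors of size $k$. By \eqref{e:minors} and Lemma~\ref{l:conc} with $M=n$ and $s=2nh(\delta)$, there are deterministic $I,J$ of size $k$ with
\[
n^{-1}\E\log|D[I,J]|\ge a-o_\delta(1).
\]

Apply Proposition~\ref{p:principal} to $D/\delta$, with $\pi$ uniform on the translates of $(I,J)$, so that $\alpha_x=k/n$. Take expectations and use translation invariance. With $\Sigma=\sum_Q\delta^{n-|Q|}|D[Q,Q]|$, we obtain
\[
\E\log\Sigma\ \ge\ \E\log|D[I,J]|+(n-k)\log\delta-\frac n2h(k/n)\ \ge\ n\big(a-o_\delta(1)\big).
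\]

Finally, $D[Q,Q]$ is a coefficient of $\det D$, regarded as a polynomial in the variables indexed by $S=Q^c$. Hence $|D[Q,Q]|\le\|\det D\|_S$. Since $\theta\le1$, Lemma~\ref{l:coef} gives
\[
\E\big(\Sigma/|\det D|\big)^\theta\le\sum_S(\delta^\theta K_1)^{|S|}=(1+K_1\delta^\theta)^n .
\]
By Jensen's inequality,
\[
\E\log|\det D|\ge\E\log\Sigma-nK_1\delta^\theta/\theta\ge n\big(a-o_\delta(1)\big).
\]
Letting $L\to\infty$ and then $\delta\to0$ proves \eqref{e:logdet}. \qed

\end{document}
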